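\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introprop}[introthm]{Proposition}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sup norms of theta lifts on compact hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a compact congruence manifold of real dimension $m$ defined by a quadratic or hermitian form, either real hyperbolic with $m\geq5$ odd, or complex hyperbolic with $m\geq6$. We prove that the theta lifts to $Y$ from $\SL_2$, respectively $\mathrm U(1,1)$, with Laplace eigenvalue $\lambda^2$ satisfy $\|\phi\|_\infty\ll\lambda^{(m-2)/2+\eps}\|\phi\|_2$, and that this exponent is attained. This solves the sup-norm problem for these families, and shows that the exponent in the lower bound of Brumley and Marshall is optimal for them.

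In the complex case we also show that lifts from an anisotropic $\mathrm U(2)$ satisfy $\|\phi\|_\infty\ll\lambda^{3/2}\|\phi\|_2$, whatever the dimension. Consequently, forms with the same Laplace and Hecke eigenvalues can have different growth exponents, and Sarnak's purity conjecture, if stated for all Hecke--Maass forms, fails in rank one.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\neq\Q$ be a totally real number field with adele ring $\A$, and let $w_0$ be a real place of $F$. Let $E$ be either $F$ or a totally imaginary quadratic extension of $F$, and put $d:=[E:F]$. Let $(V,q)$ be a hermitian space over $E$ (a quadratic space if $d=1$), of signature $(n,1)$ at $w_0$ and positive definite at the other real places. Let $G$ be its isometry group and put $m:=dn$. We assume throughout that
\[
d=1\text{ and }n\geq5\text{ is odd},\qquad\text{or}\qquad d=2\text{ and }n\geq3 .
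\]
In particular $m\geq d+4$.

For a compact open subgroup $K\subset G(\A_f)$ let $Y:=G(F)\backslash G(\A)/K_\infty K$, where $K_\infty\subset G(F_\infty)$ is maximal compact. This is a finite union of compact quotients of the real or complex hyperbolic space of real dimension $m$. As in \cite{BM1}, a \emph{Hecke--Maass form} on $Y$ is a joint eigenfunction $\phi$ of the Laplacian and of the Hecke operators away from the level. We denote its Laplace eigenvalue by $\lambda^2$, and assume $\lambda\geq1$. A sequence of forms with $\lambda\to\infty$ has \emph{exponent} $\alpha$ if $\|\phi\|_\infty=\lambda^{\alpha+o(1)}\|\phi\|_2$.

The sup-norm problem asks for these exponents. The local Weyl law gives $\alpha\leq(m-1)/2$. Rudnick and Sarnak \cite{RS} discovered that theta lifts to hyperbolic $3$-manifolds can grow like $\lambda^{1/2}$; see also \cite{Mil}. In higher dimension Donnelly \cite{Don} obtained the lower bound $\lambda^{(n-4)/2}$. For odd $n$, Brumley and Marshall \cite{BM2} improved it to $\lambda^{(n-2)/2}$, up to logarithms, using lifts from $\SL_2$. For complex hyperbolic manifolds they proved growth by an unspecified power \cite{BM1}. Sarnak's \emph{purity conjecture} (\cite{Sar}, see \cite[\S2.4]{BM2}) predicts in our setting that every exponent belongs to $\{0,\frac12,1,\dots,\frac{m-2}2\}$.

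We consider two questions. The first is to find the true size of these exceptional eigenfunctions. The second is whether purity holds. Both require upper bounds far below the local one. In negative curvature one can always save a power of $\log\lambda$ \cite{Ber}. Amplification saves a small power of $\lambda$ in dimensions $2$ and $3$ \cite{IS,BHM} and for most quasi-split groups \cite{Mar}, but our groups are not quasi-split at $w_0$. For lifts to the isotropic groups $\mathrm O(1,8r+1)$, the global upper bound of \cite{MNP} is slightly weaker than the local one.

To state our results, let $W$ be a two-dimensional skew-hermitian space over $E$ that is split at every real place, and let $H$ be its isometry group. If $W$ is split then $H$ is $\SL_2$ or $\mathrm U(1,1)$. Otherwise $d=2$ and $H$ is anisotropic. Fix a compact open subgroup $K'\subset H(\A_f)$. Let $\mathcal L_W(K,K')$ be the set of functions on $Y$ that lie in the theta lift of some irreducible cuspidal representation $\sigma$ of $H(\A)$ with $\sigma^{K'}\neq0$ (see \S\ref{ss:theta}). Implied constants may depend on $V,W,K,K'$.

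\begin{introthm}[\S\ref{sec:A}]\label{thm:A}
If $W$ is split then every $\phi\in\mathcal L_W(K,K')$ satisfies
\[
\|\phi\|_\infty\ll_\eps\lambda^{(m-2)/2+\eps}\|\phi\|_2 .
\]
\end{introthm}

This is the upper bound predicted by the purity conjecture. For $d=1$ it matches the lower bound of \cite{BM2}. It is sharp for $d=2$ as well.

\begin{introprop}[\S\ref{sec:BD}]\label{prop:B}
If $W$ is split and $K,K'$ are small enough, then $\mathcal L_W(K,K')$ contains a sequence of Hecke--Maass forms with exponent $(m-2)/2$.
\end{introprop}

The large values come from the cusps of $H$. When there are no cusps, the bound does not depend on the dimension.

\begin{introthm}[\S\ref{sec:C}]\label{thm:C}
If $W$ is anisotropic then every $\phi\in\mathcal L_W(K,K')$ satisfies
\[
\|\phi\|_\infty\ll\lambda^{3/2}\|\phi\|_2 .
\]
\end{introthm}

The Jacquet--Langlands correspondence relates the two kinds of lifts. This gives the following answer to the second question.

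\begin{introcor}[\S\ref{sec:BD}]\label{cor:D}
Let $d=2$ and let $K$ be small enough.
\begin{enumerate}[(i)]
\item There are Hecke--Maass forms $\phi_j^+,\phi_j^-$ on $Y$, having the same Laplace and Hecke eigenvalues for each $j$, such that $(\phi_j^+)$ has exponent $n-1$, while $\|\phi_j^-\|_\infty\ll\lambda_j^{3/2}\|\phi^-_j\|_2$.
\item Every real number in $(3/2,\,n-1]$ is the exponent of a sequence of Hecke--Maass forms on $Y$.
\end{enumerate}
\end{introcor}

Sarnak observed that in higher rank purity cannot be expected near the walls of the Weyl chamber (see \cite[\S2.4]{BM2}). Corollary \ref{cor:D} is of a different nature, since in rank one all large spectral parameters are far from the walls.

\begin{remark}
The forms in (ii) are linear combinations of $\phi_j^+$ and $\phi_j^-$. Thus we do not disprove the purity conjecture for forms that generate an irreducible automorphic representation. That version remains open. Part (i) shows that in any version the exponent is not a function of the unramified Hecke eigenvalues. Our results also do not cover real hyperbolic manifolds of dimension $3$ or of even dimension.
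\end{remark}

We now describe the proof of Theorem \ref{thm:A}. The form $q$ is the moment map for the unipotent subgroup of $H$, so the Whittaker coefficients of the theta kernel are sums over the quadrics $q(v)=a$. We unfold the theta integral by a device of Nelson \cite{Nel}, and estimate each vector $v$ separately. For the Gaussian test function this fails, because the lift is exponentially smaller than the individual terms. As in \cite{BR}, the remedy is to change the test vector. We apply to the Gaussian a polynomial of degree $O(\lambda)$ in the Casimir operator. The resulting function is concentrated both in a spectral window of bounded length and in a ball of radius $O(\lambda^{1/2})$. For $m\geq d+4$ no cancellation between different vectors is then needed. Theorem \ref{thm:C} is proved by bounding the $L^2$-norm of a theta kernel, an approach to sup norms used in \cite{KS}.

\section{Preliminaries}

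We put
\[
N:=m+d,\qquad k:=\frac{m-d}2,\qquad b:=\frac{N-2}4,
\]
and write $[H]:=H(F)\backslash H(\A)$, and similarly for $G$.

\subsection{Theta lifts}\label{ss:theta}
Let $\psi$ be the character of $F\backslash\A$ that equals $e^{2\pi is}$ at each real place. If $d=1$, let $\chi$ be the discriminant character of $V$. If $d=2$, fix a unitary Hecke character $\chi$ of $E$ whose restriction to $\A^\times$ is $\eta_{E/F}^{n+1}$. Let $\omega$ be the Weil representation of $H(\A)\times G(\A)$, with the splitting given by $\chi$ on $H$ and by the trivial character on $G$. Let $\Theta$ be the theta functional on $\omega$.

At a place where $W$ splits, let $TU\subset H$ be the upper triangular subgroup, with $U=\{u(s)\}$. There $\omega$ acts on Schwartz functions on $V$, the group $G$ acts linearly, and
\[
\omega(u(s))\Phi(v)=\psi(sq(v))\Phi(v),\qquad
\omega(\diag(z,\bar z^{-1}))\Phi(v)=\chi(z)|z|_E^{(n+1)/2}\Phi(zv).
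\]
For $y>0$ put $\mathbf a(y):=\diag(y^{1/2},y^{-1/2})\in H(F_{w_0})$. It sends $\Phi(v)$ to $y^{N/4}\Phi(y^{1/2}v)$.

At $w_0$ write $v=v_++v_-\in\R^m\oplus\R^d$, so that $q(v)=|v_+|^2-|v_-|^2$ and $|v|^2=|v_+|^2+|v_-|^2$. At the other real places put $|v|^2:=q(v)$. We call $\Phi\in\omega$ \emph{standard} if its component at each real place is the Gaussian $e^{-2\pi|v|^2}$. The maximal compact subgroup of $H(F_\infty)$ acts on such $\Phi$ by a character, of weight $k$ at $w_0$ and $N/2$ elsewhere. We call an automorphic form on $H$ \emph{standard} if it transforms by the same character. The lift of $\sigma$ to $Y$ is the space of $K$-invariant elements in the span of the functions
\[
\theta(\Phi,f)(x):=\int_{[H]}\Theta(\omega(g,x)\Phi)\overline{f(g)}\,dg,
\]
with $\Phi$ and $f\in\sigma$ standard.

We only consider $\sigma$ with $\sigma^{K'}\neq0$ and non-zero lift. At a real place $w\neq w_0$, such $\sigma_w$ is the discrete series representation generated by the Gaussian. Normalize the Casimir operator $\Omega$ of $\SL_2(F_{w_0})$ to act on vectors of weight $k$ as the weight $k$ Laplacian minus $1/4$. Let $t^2$ be its eigenvalue on $\sigma$. With the usual scaling of the metric, the lifts of $\sigma$ have $\lambda^2=4(b^2+t^2)$. Our statements are trivial for bounded $\lambda$, so we assume that $t$ is real and large.

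Shrinking $K$ and $K'$, we assume that they are products of local subgroups. Let $S$ be a finite set of finite places, containing those above $2$, outside which all our data are unramified. For $p\notin S$, the $H_p$-module $\omega_p^{K_p}$ is generated by the unramified vector. Moreover, the lifts of $\sigma$ are Hecke eigenfunctions at $p$, with eigenvalues determined by $\sigma_p$. For both facts see \cite{How} and \cite[Ch.~5]{MVW}. Thus it is enough to use $\Phi$ and $f$ that are unramified outside $S$.

\subsection{Passage to $\GL_2$}\label{ss:GL2}
The similitude group $\widetilde H$ of $W$ is $\GL_2$ if $d=1$. If $d=2$ it is $(D^\times\times E^\times)/F^\times$, where $D$ is the quaternion algebra ramified exactly where $W$ is not split. We use the following facts, for which see \cite{LL} and \cite[Ch.~4]{HS}.

Each $\sigma$ is obtained by restricting functions from a unitary cuspidal representation $\widetilde\sigma$ of $\widetilde H(\A)$. The local restrictions of $\widetilde\sigma$ to $H$ are finite direct sums of irreducible representations. The restriction map $\widetilde\sigma\to L^2([H])$ is a partial isometry times a scalar $\asymp1$. The last fact follows by Fourier inversion on $\widetilde H/H$, since at most four characters fix $\widetilde\sigma$ under twisting.

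Let $\pi$ be the cuspidal representation of $\GL_2(\A)$ corresponding to $\widetilde\sigma$. Its local exponents are at most $1/4$ \cite{GJ}. The analytic conductor of $\Ad\pi$ is $O(t^2)$, so by \cite{HL,BH,LiX} we have
\begin{equation}\label{eq:Ad}
L^S(1,\Ad\pi)=t^{o(1)},\qquad L^S(1+\eps,\Ad\pi)\ll_\eps t^\eps .
\end{equation}

\subsection{Norms of lifts}
For a place $p$ define a hermitian form on $\omega_p\otimes\overline{\sigma_p}$ by
\[
B_p(\Phi\otimes\bar f,\Phi'\otimes\bar f'):=\int_{H_p}\langle\omega(g)\Phi,\Phi'\rangle\,\overline{\langle\sigma(g)f,f'\rangle}\,dg .
\]
The integral converges absolutely, since for $N>4$ the matrix coefficients of $\omega_p$ are integrable on $H_p$.

Since $V$ is anisotropic, the Rallis inner product formula holds without regularization (\cite{KR,Ich,LiJ}, see \cite[\S1]{GQT}). It says that lifts of orthogonal cuspidal representations are orthogonal, and that the inner product of lifts of $\sigma$ is a fixed multiple of the product of the local forms. Let $B_S:=\bigotimes_{p\in S}B_p$. For standard data unramified outside $S$ we get
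\begin{equation}\label{eq:Rallis}
\langle\theta(\Phi,f),\theta(\Phi',f')\rangle=c_\sigma B_S(\Phi_S\otimes\bar f_S,\Phi'_S\otimes\bar f'_S),
\qquad |c_\sigma|\asymp|\Gamma(b+it)|^2 .
\end{equation}

Let us verify the size of $c_\sigma$. Up to a constant, the places outside $S$ contribute the value of a twist of $L^S(s,\Ad\pi)$ at $s=(n-1)/2\geq2$ if $d=1$, and of a twist of $L^S(s,\pi_E)$ at $s=n/2\geq3/2$ if $d=2$. This is $\asymp1$ by the bound on the exponents. The real places $w\neq w_0$ contribute a non-zero constant. At $w_0$, realize $\sigma_{w_0}$ as an induced representation and use the Iwasawa decomposition. The local integral becomes a constant multiple of
\[
\int_0^\infty\!\!\int_\R\langle\omega(u(s)\mathbf a(y))\Phi,\Phi\rangle\,y^{-1/2-it}\,ds\,\frac{dy}y
=c\int_0^\infty\frac{y^{b-it}}{(1+y)^{2b}}\frac{dy}y=c\,\frac{|\Gamma(b+it)|^2}{\Gamma(2b)} .
\]
Here $c>0$ comes from the integral of the Gaussian over the cone $q=0$. A similar factor is computed in \cite{MNP}.

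We need to invert the lift uniformly in $\sigma$. By \eqref{eq:Rallis} each $B_p$ is semi-definite. For $p\in S$ let $Q_p(\sigma)$ be the quotient of $\omega_p^{K_p}\otimes\overline{\sigma_p}$ by the radical of $B_p$, with the norm defined by $|B_p|$.

\begin{lemma}\label{lem:local}
There exist a finite-dimensional subspace $\mathcal S_p\subset\omega_p^{K_p}$ and a compact open subgroup $K_p''\subset H_p$, independent of $\sigma$, such that the quotient map has a linear section $Q_p(\sigma)\to\mathcal S_p\otimes\overline{\sigma_p}^{\,K_p''}$ of norm $O(1)$.
\end{lemma}

\begin{proof}
The central character of $\sigma$ is fixed at infinity and has bounded level, so it lies in a finite set. Hence only finitely many of the $\sigma_p$ are square integrable modulo the center. This includes the case of compact $H_p$. For each of them $Q_p(\sigma)$ is finite-dimensional, because the full local theta lift has finite length \cite[Ch.~3]{MVW}. So these cases are trivial.

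In the remaining cases $W_p$ is split, and $\overline{\sigma_p}$ is a direct summand of a principal series $I(\mu)$ that is unitary, or complementary with exponent at most $1/4$. These $I(\mu)$ form finitely many compact families. Within one family, the restriction of $\mu$ to the maximal compact subgroup of $T$ is fixed, and $I(\mu)$ is realized in a fixed space of functions on a maximal compact subgroup $K_0$. Its inner product is the composition of the pairing $(f,f')=\int_{K_0}f\bar f'$ with an isomorphism $I(\mu)\cong I(\bar\mu^{-1})$ that is continuous in $\mu$. Let $B_\mu$ be the resulting form on $\omega_p^{K_p}\otimes I(\mu)$. It is continuous in $\mu$ by dominated convergence.

We claim that $B_\mu$ has finite rank, independent of $\mu$. Let $C\subset V_p$ be the set of isotropic vectors that span a free $E_p$-module of rank one. The torus $T$ acts on $C$ freely and properly, with compact quotient. By Fourier inversion, $\int_U\langle\omega(u)\Phi,\Phi'\rangle du=\int_C\Phi\bar\Phi'$ for the natural measure on $C$. Let $\delta$ be the modulus character of $TU$, and set
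\[
J_\mu(\Phi\otimes f):=\int_T\int_{K_0}\mu\delta^{-1/2}(z)\,f(h)\,\omega(zh)\Phi\big|_C\,dh\,dz .
\]
This converges for our $\mu$, and is a locally constant section of a line bundle on $T\backslash C$. Every such section is obtained: take $\Phi$ supported near a compact subset of $C$, and $f$ supported near the identity coset. For $f'\in I(\bar\mu^{-1})$, the Iwasawa decomposition gives
\[
\int_{H_p}\langle\omega(g)\Phi,\Phi'\rangle\,(gf,f')\,dg=\int_{T\backslash C}J_\mu(\Phi\otimes f)\,\overline{J_{\bar\mu^{-1}}(\Phi'\otimes f')} .
\]
The pairing of sections on the right is non-degenerate. So the rank of $B_\mu$ is the dimension $r$ of the space of $K_p$-invariant sections. This dimension depends only on the restriction of $\mu$ to the maximal compact subgroup of $T$, which proves the claim.

By continuity and compactness there is a single finite-dimensional space $\mathcal S_p\otimes I(\mu)^{K_p''}$ on which every $B_\mu$ has rank $r$. The non-zero eigenvalues of $B_\mu$ on this space are then bounded away from zero. The orthogonal complement of the kernel gives the required section for $I(\mu)$. For a direct summand, compose it with the orthogonal projection.
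\end{proof}

Taking the tensor product of these sections over $p\in S$ and using \eqref{eq:Rallis}, we obtain the following.

\begin{prop}\label{prop:norm}
There exist standard $\Phi_1,\dots,\Phi_r$ and a compact open subgroup $K''\subset H(\A_f)$ such that every $\phi\in\mathcal L_W(K,K')$ in the lift of $\sigma$ can be written as $\phi=\sum_i\theta(\Phi_i,f_i)$, where the $f_i\in\sigma^{K''}$ are standard and
\[
\|f_i\|_2\ll|\Gamma(b+it)|^{-1}\|\phi\|_2 .
\]
\end{prop}

\subsection{Fourier coefficients}
Suppose that $W$ is split, and let $f\in\sigma^{K''}$ be standard. For $a\in F^\times$ let $f_a(g):=\int_{F\backslash\A}f(u(s)g)\psi(-as)\,ds$. The symbols $|a|$ and $\operatorname{sgn}a$ refer to the place $w_0$, and we put $\kappa:=\operatorname{sgn}(a)k/2$. For $g\in H(\A^{w_0})$ we have
\begin{equation}\label{eq:rho}
f_a(\mathbf a(y)g)=\rho_a(g)\,\frac{W_{\kappa,it}(4\pi|a|y)}{|\Gamma(\frac12+\kappa+it)|},
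\end{equation}
where $W_{\kappa,it}$ is the classical Whittaker function.

\begin{lemma}\label{lem:RS}
Let $X\geq2$ and let $g$ lie in a fixed compact set. Then $\sum_a|\rho_a(g)|^2\ll_\eps(tX)^\eps\|f\|_2^2$, where the sum is over the $a$ whose conjugates are all at most $X$ in absolute value.
\end{lemma}

\begin{proof}
Enlarge $S$ so that the compact set lies in $K''$ at the finite places outside $S$. By \S\ref{ss:GL2}, $f$ is the restriction of a vector in $\widetilde\sigma$ with comparable norm and the same equivariance. Consider its Whittaker function at $\diag(a,1)g$, as a function of the idele $a$. It is a product of four factors.
\begin{itemize}
\item At $w_0$ we have, up to a phase, the fraction in \eqref{eq:rho} with $y=1$. This is a unit vector in $L^2(\R^\times)$ \cite[\S2.4]{BH}.
\item At the other real places we have a unit vector, which is a uniformly bounded function.
\item Outside $S$, $\pi_p$ is a twist of an unramified representation. The factor has absolute value $|\lambda_\pi(\mathfrak a)|\,\mathrm N\mathfrak a^{-1/2}$. Here $\mathfrak a$ is the part of $(a)$ prime to $S$, and $\lambda_\pi$ is formed from the Hecke eigenvalues of the unramified twists.
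\item At $S$ we have a function $\mathcal W_S$ on $F_S^\times$. It is supported in a fixed bounded set, and $|\mathcal W_S|$ is invariant under a fixed open subgroup $J$ of the units.
\end{itemize}
By the Rankin--Selberg formula and \eqref{eq:Ad},
\begin{equation}\label{eq:RSnorm}
\|f\|_2^2\asymp L^S(1,\Ad\pi)\,\|\mathcal W_S\|_2^2=t^{o(1)}\|\mathcal W_S\|_2^2 .
\end{equation}
The coset $aJ$ and the ideal $\mathfrak a$ determine $a$ up to a unit, so they account for $O(X^\eps)$ terms of our sum. Also $\mathrm N\mathfrak a\ll X^{[F:\Q]}$. The sum is therefore
\[
\ll X^{O(\eps)}\|\mathcal W_S\|^2_2\sum_{\mathfrak a}\frac{|\lambda_\pi(\mathfrak a)|^2}{\mathrm N\mathfrak a^{1+\eps}}
\ll X^{O(\eps)}\|\mathcal W_S\|_2^2\,L^S(1+\eps,\Ad\pi),
\]
and we conclude by \eqref{eq:Ad} and \eqref{eq:RSnorm}.
\end{proof}

\section{Preliminaries on Whittaker functions}\label{sec:arch}

In this section we work at the place $w_0$. Let $v$ be a vector with $a:=q(v)\neq0$. All implied constants are independent of $v$. On $L^2(\R_{>0},dy/y)$ consider the operator and the vector
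\[
\Omega_a:=-\Big(y\frac d{dy}\Big)^2+4\pi^2a^2y^2-2\pi kay,\qquad u_v(y):=y^be^{-2\pi y|v|^2}.
\]
Let $\Phi_0$ be the Gaussian. The function $g\mapsto\omega(g)\Phi_0(v)$ has weight $k$, and transforms under $u(s)$ on the left by $\psi(as)$. Hence for every polynomial $P$ we have
\begin{equation}\label{eq:Cas}
\omega(\mathbf a(y))P(\Omega)\Phi_0(v)=y^{1/2}\,P(\Omega_a)u_v(y).
\end{equation}

The operator $\Omega_a$ is self-adjoint, and $\Omega_a\geq-k^2/4$. For $\tau>0$ put
\[
e_\tau(y):=\frac{W_{\kappa,i\tau}(z)}{z^{1/2}|c(\tau)|},\qquad z:=4\pi|a|y,\qquad c(\tau):=\frac{\Gamma(2i\tau)}{\Gamma(\frac12-\kappa+i\tau)} .
\]
This is a real solution of $\Omega_ae_\tau=\tau^2e_\tau$. It decays at infinity, and is asymptotic to $2\cos(\tau\log z+\mathrm{const})$ at zero. By Weyl--Titchmarsh theory \cite{Tit}, the spectral measure of $u_v$ on the positive half-line $\{\tau^2\}$ is $|\langle u_v,e_\tau\rangle|^2d\tau/2\pi$. By Stirling's formula, $|c(\tau)|\asymp\tau^{\kappa-1/2}e^{-\pi\tau/2}$ for $\tau\geq1$.

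\begin{lemma}\label{lem:e}
For large $t$ we have $\|\min(1,y)\,e_t\|^2\ll\log(2+t/|a|)$.
\end{lemma}

\begin{proof}
In the variable $\log z$, the function $e:=e_t$ satisfies $e''=(\mathcal V-t^2)e$, where $\mathcal V:=z^2/4-\kappa z$. For $z\leq t$ we have $|\mathcal V|\leq t^2/2$. In this range the logarithmic derivative of $e^2+e'^2/(t^2-\mathcal V)$ is at most $2|\mathcal V'|/t^2$ in absolute value, and this bound has integral $O(1)$. Thus $e\ll1$ and $e'\ll t$ for $z\leq t$.

The function $e'^2+(t^2-\mathcal V)e^2$ has derivative $-\mathcal V'e^2$. It is $O(t^2)$ at $z=t$ and vanishes at infinity. Since $\mathcal V'\gg t^2$ for $z\geq t$, we get $\int_t^\infty e^2\,dz/z\ll1$. The two bounds imply the lemma.
\end{proof}

For $\tau\geq1$ define
\[
M_\tau(v):=\Big(|v_+|+\frac{|v|}\tau\Big)^{-(m-1)/2}\Big(|v_-|+\frac{|v|}\tau\Big)^{-(d-1)/2}.
\]
One of $|v_\pm|$ is at least $|v|/2$, and the two exponents add up to $-2b$. Therefore
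\begin{equation}\label{eq:M}
|v|^{-2b}\ll M_t(v)\ll t^{(m-1)/2}|v|^{-2b},\qquad M_\tau(v)\leq\max(1,\tau/t)^{2b}M_t(v).
\end{equation}

\begin{lemma}\label{lem:Jac}
For $\tau\geq1$ we have $\langle u_v,e_\tau\rangle\ll|\Gamma(b+i\tau)|\,M_\tau(v)$.
\end{lemma}

\begin{proof}
Let $\alpha:=b-\kappa$ and $\beta:=b+\kappa$. Then $(\alpha,\beta)=(\frac{m-1}2,\frac{d-1}2)$ if $a<0$, and the two are exchanged if $a>0$. Define $r\geq0$ so that $|a|^{1/2}\sinh r$ and $|a|^{1/2}\cosh r$ are the smaller and the larger of $|v_\pm|$. The Laplace transform of the Whittaker function \cite[13.23.4]{DLMF} gives
\[
\langle u_v,e_\tau\rangle=\frac{|\Gamma(b+i\tau)|^2\,\varphi(r)}{(4\pi|a|)^b\,\Gamma(\alpha+\frac12)\,|c(\tau)|},\qquad
\varphi(r):={}_2F_1\big(b+i\tau,b-i\tau;\alpha+\tfrac12;-\sinh^2r\big).
\]
The power series shows that $\varphi\ll1$ and $\varphi'\ll\tau$ for $r\leq r_0/\tau$, where $r_0>0$ is a small constant. The function $\gamma:=(\sinh r)^\alpha(\cosh r)^\beta\varphi$ satisfies
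\[
\gamma''+4\tau^2\gamma=\Big(\frac{\alpha(\alpha-1)}{\sinh^2r}-\frac{\beta(\beta-1)}{\cosh^2r}\Big)\gamma .
\]
The coefficient on the right has $L^1$-norm $O(\tau)$ on $[r_0/\tau,\infty)$. By Gr\"onwall's inequality, $|\gamma|+|\gamma'|/\tau\ll\tau^{-\alpha}$ on that interval. Hence $\varphi(r)\ll(1+\tau\sinh r)^{-\alpha}(\cosh r)^{-\beta}$ for all $r$. Since $|\Gamma(b+i\tau)/c(\tau)|\asymp\tau^\alpha$, we obtain
\[
\langle u_v,e_\tau\rangle\ll|\Gamma(b+i\tau)|\,\big(|a|^{1/2}/\tau+|a|^{1/2}\sinh r\big)^{-\alpha}\big(|a|^{1/2}\cosh r\big)^{-\beta}.
\]
The lemma follows, because $|v|\asymp|a|^{1/2}\cosh r\asymp|a|^{1/2}(1+\sinh r)$.
\end{proof}

We can now construct the test vector.

\begin{prop}\label{prop:P}
For large $t$ there exists a real polynomial $P$, independent of $v$, such that $P(t^2)\neq0$ and for every integer $j\geq0$
\[
\|y^jP(\Omega_a)u_v\|\ll_j|P(t^2)\,\Gamma(b+it)|\,M_t(v)\,(t/|v|^2)^j .
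\]
\end{prop}

\begin{proof}
Let $\ell:=\lfloor t\rfloor$, and let $P_1(\tau)$ be the Taylor polynomial of degree $4\ell$ of $\cosh(\pi\tau/2)$. For $\tau\geq0$, termwise comparison gives
\[
0\leq P_1(\tau)\leq\min\big(e^{\pi\tau/2},\,2^{4\ell}e^{\pi\tau/4}\big).
\]
At $\tau=t$ the omitted terms add up to at most $\frac{\pi t}{8\ell}\sinh(\pi t/2)$. Thus $P_1(t)\asymp e^{\pi t/2}$.

Let $T_i$ be the Chebyshev polynomials, and put
\[
P_2(\tau):=\frac1\ell\sum_{i=1}^\ell T_{2i}\Big(\frac1{20}\Big)T_{2i}\Big(\frac\tau{20t}\Big).
\]
From $T_i(\cos\vartheta)=\cos i\vartheta$ we get $P_2(t)=\frac12+O(1/t)$. Orthogonality of the cosines gives $\int_0^{20t}P_2^2\,d\tau\ll1$. Moreover, $P_2$ is uniformly bounded on each bounded subset of $\mathbb C$, and $|P_2(\tau)|\leq(\tau/10t)^{2\ell}\leq e^{\tau/5}$ for $\tau\geq20t$.

Both polynomials are even. Define $P(\tau^2):=P_1(\tau)P_2(\tau)$. Then $\deg P\leq3\ell$ and $|P(t^2)\Gamma(b+it)|\asymp t^{b-1/2}$. For $\tau\geq20t$ we have $2^{4\ell}\leq e^{\tau/7}$, and so $|P(\tau^2)|e^{-\pi\tau/2}\leq e^{-\tau/3}$.

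We compute $\|P(\Omega_a)u_v\|^2$ by the spectral theorem. The spectrum in $[-k^2/4,1]$ contributes $O(\|u_v\|^2)=O(|v|^{-4b})$. For the rest we use Lemma \ref{lem:Jac} and \eqref{eq:M}. Since $b\geq1$, we get
\[
\frac{\|P(\Omega_a)u_v\|^2}{M_t(v)^2}\ll1+\int_1^{20t}P_2(\tau)^2\tau^{2b-1}d\tau+\int_{20t}^\infty\tau^{6b}e^{-2\tau/3}d\tau\ll t^{2b-1}.
\]
This proves the case $j=0$.

Now put $\zeta:=2\pi y|v|^2$. Then $P(\Omega_a)u_v=\zeta^be^{-\zeta}R(\zeta)$ for a polynomial $R$ of degree at most $6\ell$. By the three-term recurrence for Laguerre polynomials, multiplication by $\zeta$ has norm $O(l+1)$ on the polynomials of degree at most $l$ in $L^2(\zeta^{2b-1}e^{-2\zeta}d\zeta)$. Applying this $j$ times gives the general case.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Let $W$ be split. Let $\operatorname{ht}$ be the pullback to $H(\A)$ of the usual height function on $\mathrm{PGL}_2(\A)$, so that $\operatorname{ht}(\mathbf a(y))=y$. The next lemma is a version of the identity used in \cite{Nel}.

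\begin{lemma}\label{lem:unfold}
There is a function $h$ on $\R_{>0}$ with $h(y)\ll_j\min(1,y^j)$ for all $j\geq0$, such that $\sum_{\gamma\in TU(F)\backslash H(F)}h(\operatorname{ht}(\gamma g))=1$ for all $g\in H(\A)$.
\end{lemma}

\begin{proof}
Let $\xi_F$ be the completed zeta function of $F$. The Eisenstein series $\mathcal E(s,g):=\xi_F(2s)\sum_\gamma\operatorname{ht}(\gamma g)^s$ is invariant under $s\mapsto1-s$. Its only poles are simple ones at $0$ and $1$, with non-zero constant residues. Put
\[
h(y):=\frac1{2\pi i}\int_{\operatorname{Re}s=2}e^{(s-1/2)^2}(2s-1)\xi_F(2s)\,y^s\,ds .
\]
The only pole of the integrand is a simple one at $s=0$, so the bounds follow by shifting the contour. The sum over $\gamma$ is the same integral with $\mathcal E(s,g)$ in place of $\xi_F(2s)y^s$. That integrand is odd under $s\mapsto1-s$, so the sum equals its residue at $s=1$. We divide $h$ by this constant.
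\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $A\lesssim B$ for $A\ll_\eps t^{O(\eps)}B$. Fix a standard $\Phi=\Phi_0\otimes\Phi^{w_0}$, and let $f\in\sigma^{K''}$ be standard with $\|f\|_2=1$. We will show that
\begin{equation}\label{eq:goal}
\|\theta(\Phi,f)\|_\infty\lesssim|\Gamma(b+it)|\,\big(t^{(m-2)/2}+t^{N/4}\big).
\end{equation}
The assumption $m\geq d+4$ means that $N/4\leq(m-2)/2$. So \eqref{eq:goal} and Proposition \ref{prop:norm} imply the theorem.

\emph{Step 1. Unfolding.} Since $[G]$ is compact, we may take $x$ in a fixed compact subset of $G(\A)$. Let $P$ be as in Proposition \ref{prop:P}. As $\Omega$ is symmetric, $\theta(P(\Omega)\Phi,f)=P(t^2)\theta(\Phi,f)$. Insert the identity of Lemma \ref{lem:unfold} into the theta integral, unfold, and integrate over $U(F)\backslash U(\A)$. This is justified by the rapid decay of $f$, and gives
\[
P(t^2)\,\theta(\Phi,f)(x)=\int_{T(F)U(\A)\backslash H(\A)}h(\operatorname{ht}g)\sum_{0\neq v\in V}\omega(g,x)P(\Omega)\Phi(v)\,\overline{f_{q(v)}(g)}\,dg .
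\]
The term $v=0$ disappears because $f$ is cuspidal. For the other terms $q(v)\neq0$, because $V$ is anisotropic.

We use the Iwasawa decomposition and the compactness of the norm one idele class group of $E$. They show that, modulo the maximal compact subgroup at $w_0$, the domain is covered by the elements $\mathbf a(y)g$ with $g$ in a compact subset of $H(\A^{w_0})$. There the height is $\asymp y$ and the measure in $y$ is $dy/y^2$. By \eqref{eq:rho} and Stirling's formula,
\[
f_a(\mathbf a(y)g)\ll|\rho_a(g)|\,(|a|y/t)^{1/2}\,|e_t(y)| .
\]

In what follows, the quantities $|v|$, $v_\pm$, $u_v$ and $M_t(v)$ refer to the vector $x_{w_0}^{-1}v$. By Cauchy--Schwarz,
\[
\int_0^\infty\min(1,y^{j+1})\,|P(\Omega_a)u_v|\,|e_t|\,\frac{dy}y\leq\|\min(1,y^j)P(\Omega_a)u_v\|\cdot\|\min(1,y)e_t\| .
\]
Now apply \eqref{eq:Cas}, Proposition \ref{prop:P}, Lemma \ref{lem:e}, and the inequality $|q(v)|\leq|v|^2$. We find that $|\theta(\Phi,f)(x)|/|\Gamma(b+it)|$ is bounded by a constant depending on $j$ times
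\begin{equation}\label{eq:sum}
t^{-1/2}\sup_g\sum_{v\neq0}|\omega(g,x)\Phi^{w_0}(v)|\,|\rho_{q(v)}(g)|\,|v|\,M_t(v)\min\Big(1,\frac t{|v|^2}\Big)^j\log\Big(2+\frac t{|q(v)|}\Big).
\end{equation}

\emph{Step 2. Truncation.} The sum is supported on a fixed lattice $\Lambda\subset V$. Let $\langle v\rangle$ be one plus the largest length of $v$ at the real places other than $w_0$. The first factor in the sum decays faster than any power of $\langle v\rangle$. By the product formula,
\[
|v|^2\geq|q(v)|\gg\langle v\rangle^{-2[F:\Q]} .
\]
By Lemma \ref{lem:RS} and \eqref{eq:M}, the remaining factors grow at most polynomially. Take $j$ large in terms of $\eps$. With an error $O(1)$, we may then restrict the sum to
\[
\Lambda_t:=\{0\neq v\in\Lambda:\ \langle v\rangle\leq t^\eps,\ |v|\leq t^{1/2+\eps}\}.
\]
On $\Lambda_t$ we have $|v|\gtrsim1$ and $|\rho_{q(v)}|\lesssim1$, and the logarithm is $\lesssim1$. Each unit ball in $\R^m\oplus\R^d$ contains $\lesssim1$ points of $\Lambda_t$. It remains to estimate $t^{-1/2}\sum_{v\in\Lambda_t}|\rho_{q(v)}|\,|v|\,M_t(v)$.

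\emph{Step 3. Vectors with $|v_+|\leq1$.} For $R\geq1$ there are $\lesssim R^d$ such vectors with $|v|\leq R$. By \eqref{eq:M} and a dyadic decomposition, their contribution is
\[
\lesssim t^{-1/2}\,t^{(m-1)/2}\sum_{1\leq R=2^i\leq t}R^{d+1-2b}\lesssim t^{(m-2)/2},
\]
since $d+1-2b=(d+4-m)/2\leq0$.

\emph{Step 4. Vectors with $|v_+|>1$.} For each $a$, the number of $v\in\Lambda_t$ with $q(v)=a$ is $\lesssim t^{(N-2)/2}$. Indeed, diagonalize $q$ as a quadratic form in $N$ variables over $F$, and fix all coordinates but two. What remains is a norm equation in a quadratic field extension of $F$. It has $\lesssim1$ solutions of height $t^{O(1)}$, by the divisor bound and the unit theorem. Hence Lemma \ref{lem:RS} gives
\[
\sum_{v\in\Lambda_t}|\rho_{q(v)}|^2\lesssim t^{(N-2)/2}.
\]

Next, the sum of $M_t(v)^2$ over $v\in\Lambda_t$ with $|v_+|>1$ is $\lesssim t$. Indeed, if $d=1$ or $|v_-|\geq1$, use $M_t(v)^2\leq|v_+|^{1-m}|v_-|^{1-d}$. The sums over $v_+$ and $v_-$ then each give $\lesssim t^{1/2}$. If $d=2$ and $|v_-|<1$, use $M_t(v)^2\leq t|v_+|^{-m}$.

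Since $|v|\lesssim t^{1/2}$, Cauchy--Schwarz bounds the contribution of these vectors by $\lesssim t^{(N-2)/4}\,t^{1/2}=t^{N/4}$. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Now $d=2$ and $W$ is anisotropic. Fix a standard $\Phi$, and let $f\in\sigma$ be standard with $\|f\|_2=1$. By Proposition \ref{prop:norm} it is enough to prove that $\theta(\Phi,f)(x)\ll t^{3/2}|\Gamma(b+it)|$.

Let $L$ be the lowering operator at $w_0$, normalized so that $L^*L=\Omega+(l-1)^2/4$ on vectors of weight $l$. For $M\geq0$ we have $L^{*M}L^Mf=\ell_Mf$, where
\[
\ell_M:=\prod_{i=0}^{M-1}\Big(t^2+\big(i+\tfrac{1-k}2\big)^2\Big)=\left|\frac{\Gamma(M+\frac{1-k}2+it)}{\Gamma(\frac{1-k}2+it)}\right|^2 .
\]
Let $\Theta_M(g):=\Theta(\omega(g,x)L^M\Phi)$. Then $\langle\Theta_M,L^Mf\rangle=\ell_M\,\theta(\Phi,f)(x)$ and $\|L^Mf\|_2^2=\ell_M$. Therefore
\begin{equation}\label{eq:CS}
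|\theta(\Phi,f)(x)|^2\leq\ell_M^{-1}\|\Theta_M\|_2^2 .
\end{equation}
Since $k=2b-1$ when $d=2$, Stirling's formula gives
\begin{equation}\label{eq:ell}
\ell_M^{-1}\asymp t^2\,|\Gamma(b+it)|^2/M!^2\qquad\text{for }|M-t^2|\leq t .
\end{equation}

The operator $L$ kills the Gaussian on $\R^m$. On functions of $v_-\in\R^2$ it acts as $A_1A_2$, where $A_1,A_2$ is an orthonormal pair of creation operators. For $z\in\mathbb C^2$ the coherent state
\[
e^{-(|z_1|^2+|z_2|^2)/2}\exp(z_1A_1+z_2A_2)\Phi
\]
is a translate of $\Phi$ by an element of the Heisenberg group.

The theta function of $\Phi$ is a continuous function on the adelic quotient of the semidirect product of the Heisenberg group with $H\times G$. This quotient is compact, since both $H$ and $G$ are anisotropic. Hence, uniformly in $g$, $x$ and $z$,
\[
\sum_{i,j\geq0}\Theta\big(\omega(g,x)A_1^iA_2^j\Phi\big)\frac{z_1^iz_2^j}{i!\,j!}\ll e^{(|z_1|^2+|z_2|^2)/2}.
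\]
Apply Parseval's identity on the torus $|z_1|=|z_2|=t$, and keep only the terms with $i=j$. We get
\[
\sum_M\frac{|\Theta_M(g)|^2}{M!^2}\Big(\frac{t^{2M}e^{-t^2}}{M!}\Big)^2\ll1 .
\]
For the $\asymp t$ integers $M$ with $|M-t^2|\leq t$, the expression in parentheses is $\asymp1/t$. Integrating over $[H]$, we find such an $M$ with $\|\Theta_M\|_2^2\ll t\,M!^2$. The required bound now follows from \eqref{eq:CS} and \eqref{eq:ell}. \qed

\section{Proof of Proposition \ref{prop:B} and Corollary \ref{cor:D}}\label{sec:BD}

\subsection{Construction of the forms}
Let $W^+$ be the split space. If $d=2$, choose two finite places $p_1,p_2$ inert in $E$, and let $W^-$ be the space that is non-split exactly at $p_1$ and $p_2$. We mark objects attached to $W^\pm$ by the same sign. Fix $a\in F^\times$ that is negative at $w_0$ and positive at the other real places. Choose $S$ so that both spaces are unramified outside $S$, $a$ is a unit outside $S$, and $|S|+[F:\Q]$ is odd.

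Let $\chi_0:=\chi|_{\A^\times}$. For each $p\in S$ fix a supercuspidal representation $\pi_p$ of $\GL_2(F_p)$ with central character $\chi_{0,p}$. For real $w\neq w_0$ let $\pi_w$ be the discrete series of weight $N/2$. Let $D_0$ be the quaternion algebra ramified at $S$ and at these real places.

Consider the automorphic forms on $D_0^\times$ with central character $\chi_0$ and weight $k$ at $w_0$, whose types at the ramified places correspond to the $\pi_p$ and $\pi_w$, and which are unramified elsewhere. They are the sections of a vector bundle on a compact hyperbolic orbifold. This bundle is non-zero, since the central characters are compatible. Indeed, at a real place $-1$ acts on the Gaussian by $\chi_0(-1)$. So the Laplacian on the bundle has unbounded spectrum. By the Jacquet--Langlands correspondence we obtain cuspidal representations $\pi_j$ of $\GL_2(\A)$ with the prescribed components, unramified outside $S$, and with $t_j\to\infty$.

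Each $\pi_j$ gives a representation $\widetilde\sigma_j^\pm$ of $\widetilde H^\pm(\A)$, on which the scalars act by $\chi$. Take a standard pure tensor in $\widetilde\sigma_j^\pm$ that is spherical outside $S$. At each $p\in S$ choose its component to be independent of $j$ and to lie in an irreducible $H^\pm_p$-summand. Let $f_j^\pm$ be its restriction to $H^\pm(\A)$. We can arrange that $f_j^\pm\neq0$, as follows.

For $W^+$, choose the components at $S$ so that $\mathcal W_S(a)\neq0$. Then \eqref{eq:RSnorm} shows that the coefficients \eqref{eq:rho} of $f_j^+$ satisfy
\begin{equation}\label{eq:big}
|\rho_a(1)|=t_j^{o(1)}\|f_j^+\|_2\neq0 .
\end{equation}
For $W^-$, we have $\A^\times=F^\times\,\mathrm N(\A_E^\times)\,F_{p_1}^\times$, because $p_1$ is inert. Looking at similitude factors, we see that $\widetilde H^-(\A)$ is the product of $\widetilde H^-(F)$, the center, $H^-(\A)$ and $\widetilde H^-(F_{p_1})$. So the restriction is non-zero for some choice of the component at $p_1$. That component lies in a fixed finite-dimensional space. After passing to a subsequence, one member of a basis adapted to the summands works for all $j$.

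Thus $f_j^\pm$ generates an irreducible representation $\sigma_j^\pm$ whose components $\sigma_p^\pm$ at $p\in S$ do not depend on $j$.

\begin{lemma}
For $p\in S$, the form $B_p$ on $\omega_p\otimes\overline{\sigma_p^\pm}$ is non-zero.
\end{lemma}

\begin{proof}
If $p$ splits in $E$, then $H_p=\GL_2(F_p)$ acts freely and properly on the $2\times(n+1)$ matrices of rank two. So $\omega_p$ contains $C_c^\infty(H_p)$, and the claim is clear.

Otherwise $H_p$ has compact center, and $\sigma_p^\pm$ is supercuspidal and non-trivial on the derived group. By the conservation relation \cite{SZ}, its first occurrence dimensions in the Witt tower of $V_p$ and in the companion tower add up to $8$ if $d=1$, and to $6$ if $d=2$. Both dimensions are positive and have the parity of $n+1$. Hence both are at most $n+1$. By persistence, $\sigma_p^\pm$ is a quotient of $\omega_p$. Being supercuspidal, it is also a subrepresentation. Thus $B_p\neq0$ by Schur orthogonality.
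\end{proof}

Since $\sigma_p^\pm$ is irreducible, we can choose a standard $\Phi^\pm$, unramified outside $S$, such that $\Phi_S^\pm\otimes\bar f_S^\pm$ is not in the radical of $B_S$. Let $K$ fix $\Phi^\pm$, and shrink it so that every $p\in S$ divides the level. By \eqref{eq:Rallis}, the functions $\phi_j^\pm:=\theta(\Phi^\pm,f_j^\pm)$ are non-zero Hecke--Maass forms on $Y$, and
\begin{equation}\label{eq:L2}
\|\phi_j^\pm\|_2\asymp|\Gamma(b+it_j)|\,\|f_j^\pm\|_2 .
\end{equation}

\subsection{Proof of Proposition \ref{prop:B}}
We drop the indices $j$ and $+$. As in \cite{RS,BM2}, we relate the values of $\phi$ to a Fourier coefficient of its lift back to $H$. For standard $\Phi'$ unramified outside $S$, put
\[
f'(g):=\int_{[G]}\Theta(\omega(g,x)\Phi')\,\overline{\phi(x)}\,dx .
\]
Since $V$ is anisotropic, the constant term of $f'$ is a multiple of $\int\bar\phi=0$. So $f'$ is cuspidal. By the Rallis formula it lies in $\sigma$. More precisely, it is obtained from $c_\sigma f$ by replacing $f_S$ with
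\[
\int_{H(F_S)}\langle\omega(g)\Phi'_S,\Phi_S\rangle\,\sigma(g)^{-1}f_S\,dg .
\]
As a function of $\Phi'_S$, this is a non-zero equivariant map to $\sigma_S$, and it does not depend on $j$. It is therefore onto, and we can fix $\Phi'$ so that $f'=c_\sigma f$ for all $j$.

Taking the $a$-th Fourier coefficient, we obtain for $y\geq1$
\[
|c_\sigma f_a(\mathbf a(y))|\leq\|\phi\|_\infty\int_{[G]}\sum_{q(v)=a}|\omega(\mathbf a(y),x)\Phi'(v)|\,dx\ll\|\phi\|_\infty\,y^{N/4-m/2}e^{-2\pi|a|y}.
\]
For the last bound, use Witt's theorem to unfold the integral to the adelic quadric $q=a$. Only the place $w_0$ depends on $y$. There $|v|^2=|a|+2|v_+|^2$, and the integral over $v_+\in\R^m$ gives the factor $y^{-m/2}$.

We have $N/4-m/2=-k/2=\kappa$, and $W_{\kappa,it}(z)\sim z^\kappa e^{-z/2}$ as $z\to\infty$. Letting $y\to\infty$ in \eqref{eq:rho}, we get
\[
\|\phi\|_\infty\gg\frac{|c_\sigma\,\rho_a(1)|}{|\Gamma(\frac{1-k}2+it)|}.
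\]
Now \eqref{eq:Rallis}, \eqref{eq:big} and \eqref{eq:L2} give
\[
\frac{\|\phi\|_\infty}{\|\phi\|_2}\gg t^{-\eps}\,\frac{|\Gamma(b+it)|}{|\Gamma(\frac{1-k}2+it)|}\asymp t^{\,b+k/2-1/2-\eps}=t^{(m-2)/2-\eps}.
\]
Together with Theorem \ref{thm:A}, this shows that the exponent is $(m-2)/2$. \qed

\subsection{Proof of Corollary \ref{cor:D}}
The representations $\sigma_j^+$ and $\sigma_j^-$ have the same parameter $t_j$ and the same Satake parameters outside $S$. Thus $\phi_j^+$ and $\phi_j^-$ have the same Laplace and Hecke eigenvalues. We have just shown that $(\phi_j^+)$ has exponent $(m-2)/2=n-1$, and Theorem \ref{thm:C} applies to $\phi_j^-$. This proves (i).

For (ii), normalize both forms in $L^2(Y)$. Given $3/2<\alpha<n-1$, put
\[
\phi_j:=\phi_j^-+\lambda_j^{\alpha-(n-1)}\phi_j^+ .
\]
This is a Hecke--Maass form, and $\|\phi_j\|_2\to1$. The first summand is $O(\lambda_j^{3/2})$ everywhere, and the second has sup norm $\lambda_j^{\alpha+o(1)}$. Hence $(\phi_j)$ has exponent $\alpha$. The case $\alpha=n-1$ is covered by (i). \qed

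\end{document}
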